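\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}
\newtheorem{Thm}{\bf Theorem}[subsection]
\newtheorem{Lem}[Thm]{\bf Lemma}
\newtheorem{Cor}[Thm]{\bf Corollary}
\newtheorem{Pro}[Thm]{\bf Proposition}
\newtheorem{ThmA}{\bf Theorem}
\newtheorem{CorA}{\bf Corollary}
\renewcommand{\theThmA}{\Alph{ThmA}}
\renewcommand{\theCorA}{\Alph{CorA}}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\LZ}{L\mathbb{Z}}
\newcommand{\Bl}{\mathbb{B}(\ell^2)}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\newcommand{\dist}{\mathrm{dist}}

\title{\bf On free quantum group factors\\ which are free Araki--Woods factors}
\author{Claude}
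\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the von Neumann algebra of the free unitary quantum group $A_u(F)$ is a free Araki--Woods factor if $F\bar F=\pm1$ and one eigenvalue of $F^*F$ is sufficiently large compared with the sum of the others. Such matrices exist in every size $n\geq3$. For the free orthogonal quantum group $A_o(F)$, the same holds after taking the free product with $L\mathbb{Z}$.
\end{abstract}

\section{\bf Introduction}

For $F\in\mathrm{GL}(n,\mathbb{C})$, the \textit{free unitary quantum group} $A_u(F)$ is the universal compact quantum group with a unitary corepresentation $u$ for which $F\bar uF^{-1}$ is also unitary. When $F\bar F=\pm1$, the further relation $u=F\bar uF^{-1}$ defines the \textit{free orthogonal quantum group} $A_o(F)$. Their duals are quantum counterparts of free groups.

Unless $F$ is a multiple of a unitary, the Haar state is not a trace. The natural objects of comparison are then Shlyakhtenko's \textit{free Araki--Woods factors} \cite{Sh97}. For each countable subgroup $\Lambda\neq\{1\}$ of $\mathbb{R}_+^*$ there is exactly one almost periodic free Araki--Woods factor $T_\Lambda$ with Sd invariant $\Lambda$.

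Much of the work on free quantum group algebras has consisted in establishing properties that they share with these factors. Vaes and Vergnioux proved generalized solidity of $L^\infty(A_o(F))$, and factoriality for a range of $F$ \cite{VV07}. De Commer, Freslon and Yamashita proved weak amenability, and in an appendix to their paper Vaes computed the Sd invariant of $L^\infty(A_u(F))$ \cite{DFY14}. Isono introduced bi-exactness of discrete quantum groups and deduced the absence of Cartan subalgebras \cite{Is15}.

Behind these results is the question of whether the algebras actually are free Araki--Woods factors. For $n=2$, Banica showed that $L^\infty(A_u(1_2))\cong L\mathbb{F}_2$ \cite{Ba97}, and De Commer showed that $L^\infty(A_u(F))$ is always a free Araki--Woods factor \cite{DC09}. This case rests on $A_o(F)=\mathrm{SU}_q(2)$, whose von Neumann algebra is of type I. For $n\geq3$, Brannan and Kirkpatrick found free Araki--Woods factors as limits in distribution when the quantum dimension tends to infinity \cite{BK16}, while Brannan and Vergnioux proved that $L^\infty(A_o(1_n))$ is not a free group factor \cite{BV18}. As far as we know, $L^\infty(A_u(F))$ has not been identified for any $F$ of size $n\geq3$.

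In this paper we give such an identification in every size. Write $\Lambda_F$ for the group generated by the eigenvalues of $F^*F\otimes F^*F$.

\begin{ThmA}\label{A}
For every $K\geq1$ there is $\lambda(K)>0$ with the following property. Let $n\geq3$, and let $F\in\mathrm{GL}(n,\mathbb{C})$ satisfy $F\bar F=\pm1$ and
\begin{equation}\label{hyp}
\mathrm{Tr}(F^*F)-\|F\|^2\leq K,\qquad \|F\|^2\geq\lambda(K).
\end{equation}
Then $L^\infty(A_u(F))\cong T_{\Lambda_F}$, by an isomorphism which carries the Haar state to the free quasi-free state.
\end{ThmA}

For each $n\geq 3$, the theorem covers a non-empty open subset of $\{F\mid F\bar F=\pm1\}$. It classifies the corresponding factors completely, and shows that they do not remember $n$.

\begin{CorA}
\begin{itemize}
\item[$\rm(1)$] Two factors $L^\infty(A_u(F))$ and $L^\infty(A_u(F'))$ as in Theorem~\ref{A}, with $F$ and $F'$ of any sizes, are isomorphic if and only if $\Lambda_F=\Lambda_{F'}$. The centralizer of the Haar state is $L\mathbb{F}_\infty$.
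\item[$\rm(2)$] Let $F_n\bar F_n=1$, and let $F_n^*F_n$ have eigenvalues $\lambda,1,\ldots,1,\lambda^{-1}$. Given $n_0$, for all large $\lambda$ the algebras $L^\infty(A_u(F_n))$, $3\leq n\leq n_0$, are all isomorphic to the free Araki--Woods factor of type $\mathrm{III}_{1/\lambda}$.
\end{itemize}
\end{CorA}

In the orthogonal case we determine the algebra up to one free Haar unitary.

\begin{ThmA}\label{B}
Let $F$ be as in Theorem~\ref{A}. Then there is a state preserving isomorphism $L^\infty(A_o(F))*\LZ\cong T_{\Lambda_F}$.
\end{ThmA}

For these $F$, every property of $T_{\Lambda_F}$ which passes to subalgebras with expectation therefore holds for both quantum group algebras. Strong solidity \cite{BHV18} is one example, and it is obtained here without using bi-exactness or weak amenability of the quantum groups. We do not settle the question for general $F$, and we do not remove $\LZ$ from Theorem~\ref{B}.

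Let us describe the proof. The two columns of $u$ belonging to the extreme eigenvalues of $F^*F$ raise and lower a height function. This singles out a subalgebra $N$, which we think of as the past. The remaining columns form an isometry $x$, and we move $x$ by a free diffusion while keeping $N$ fixed. The action of $A_o(F)$ forces this diffusion to be stationary and lets us compute its time reversal exactly. Condition \eqref{hyp} makes the diffusion contractive. Hence $x$ is a function of the reversed noise and of $N$, and it depends on $N$ only weakly. Once this dependence is removed, what is left of the quantum group is a type I algebra, free from the reversed noise.

Guionnet and Shlyakhtenko used loss of memory of free diffusions to embed free Gibbs laws into free group factors \cite{GS09}. Time reversal of tracial free diffusions was studied by Dabrowski \cite{Da14}. Our stochastic calculus adapts that of Biane and Speicher \cite{BS98} to eigenoperators. Earlier perturbative isomorphism theorems use free transport \cite{GS14,Ne15}. They require conjugate variables, which the entries of $u$ do not have, since they satisfy algebraic relations.

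\bigskip

\noindent
Throughout the paper, von Neumann algebras are equipped with faithful normal states, all denoted by $\varphi$. Free products are taken with respect to these states, and $\cong$ means a state preserving isomorphism.

\section{\bf Preliminaries}

\subsection{\bf Free Araki--Woods factors}

An element $a$ is an \textit{eigenoperator of weight} $w(a)>0$ if $\varphi(ab)=w(a)\varphi(ba)$ for all $b$. Weights are multiplicative and $w(a^*)=w(a)^{-1}$. The polar part of $a$ has the same weight, so the left support $q$ of $a$ satisfies $\varphi(q)\leq w(a)$. A subalgebra $A$ generated by eigenoperators admits a $\varphi$-preserving conditional expectation $E_A$, and $E_A$ preserves weights.

Consider a countable family of eigenoperators whose span is closed under adjoints. It is a \textit{Gaussian family free from} $A$ if its members are centered and satisfy the Wick rule
\begin{equation}\label{wick}
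\varphi(g_1a_1g_2\cdots g_ma_m)=\sum_{l=2}^m\varphi(g_1g_l)\,\varphi(a_1g_2\cdots a_{l-1})\,\varphi(a_lg_{l+1}\cdots a_m)\qquad(a_k\in A).
\end{equation}
We use the following results from \cite{Sh97}.
\begin{itemize}
\item If the weights of a Gaussian family generate $\Lambda\neq\{1\}$, then the family generates $T_\Lambda$ with its free quasi-free state. In particular $T_\Lambda*T_{\Lambda'}\cong T_{\Lambda\Lambda'}$ and $T_\Lambda*\LZ\cong T_\Lambda$.
\item The Sd invariant of $T_\Lambda$ is $\Lambda$, and the centralizer of the state is $L\mathbb{F}_\infty$.
\item For $0<\mu<1$, give $\Bl$ the state with eigenvalues $(1-\mu)\mu^m$, $m\geq0$. Then $\Bl*\LZ\cong T_{\mu^{\mathbb{Z}}}$.
\end{itemize}
The next lemma is a form of the compression technique in \cite{Sh97}. Corners carry the normalized state.

\begin{Lem}\label{corner}
Let $V\in A$ be an isometry of weight $\mu<1$ and put $e=1-VV^*$. Let $C$ be generated by a non-zero Gaussian family whose weights generate a possibly trivial group $\Lambda$. Then $A*C\cong\Bl\otimes(eAe*T_{\Lambda\mu^{\mathbb{Z}}})$. Consequently:
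\begin{itemize}
\item[$\rm(1)$] If $A$ contains finitely many isometries whose weights are less than $1$ and generate $\Lambda\neq\{1\}$, then $A*\LZ\cong A*T_\Lambda$.
\item[$\rm(2)$] If $A$ is generated by $V$ and a Haar unitary of $eAe$, and $\mu\in\Lambda$, then $A*T_\Lambda\cong T_\Lambda$.
\end{itemize}
\end{Lem}
\begin{proof}
The elements $V^keV^{*l}$ are matrix units whose diagonal sums to $1$. The corner $e(A*C)e$ is generated by $eAe$ and the elements $eV^{*k}gV^le$, which have weight $\mu^{l-k}w(g)$. For $a\in e(A*C)e$ we have $\varphi(V^kaV^{*l})=\delta_{k,l}\mu^k\varphi(a)$. So \eqref{wick} for $g$ gives \eqref{wick} for these elements over $eAe$. This proves the first assertion.

Applying it to a semicircular element and to $T_{\mu^{\mathbb{Z}}}$ gives $A*\LZ\cong A*T_{\mu^{\mathbb{Z}}}\cong(A*T_{\mu^{\mathbb{Z}}})*\LZ$. Iteration proves (1). In (2) we have $eAe=\LZ$, and hence
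\[
A*T_\Lambda\cong\Bl\otimes T_\Lambda\cong\Bl*T_\Lambda\cong\Bl*\LZ*T_\Lambda\cong T_\Lambda.\qedhere
\]
\end{proof}

\begin{Lem}\label{even}
Let $A$ carry a state preserving $\mathbb{Z}/2\mathbb{Z}$-grading and contain an odd unitary $o$ of weight $1$. Let $C$ be generated by a Gaussian family whose weights generate $\Lambda\neq\{1\}$, and declare this family odd. Then the even part of $A*C$ is isomorphic to $A_{\rm ev}*T_\Lambda$.
\end{Lem}
\begin{proof}
Inserting $o^*o$ into an even word shows that the even part is generated by $A_{\rm ev}$ and the elements $og$ and $go^*$. The state vanishes on odd elements and is invariant under $\mathrm{Ad}\,o$. So \eqref{wick} shows that these elements form a Gaussian family free from $A_{\rm ev}$, with the same weights as before.
\end{proof}

\subsection{\bf Free orthogonal quantum groups}

Let $F\bar F=\pm1$. By \cite{BDV06} we may assume that the index set $I$ has an involution $i\mapsto\bar i$, and that the only non-zero entries of $F$ are real numbers $F_{i\bar i}=f_i$. Put $\lambda_i=f_i^{-2}$ and $d=\sum_i\lambda_i$, so that $\lambda_{\bar i}=\lambda_i^{-1}$. For a matrix $\xi$ whose index sets are invariant under the involution, define
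\[
(\xi^\sharp)_{ij}=f_if_j^{-1}\,\xi_{\bar i\bar j}^*,
\]
and call $\xi$ \textit{real} if $\xi^\sharp=\xi$. The algebra $M=L^\infty(A_o(F))$ is generated by a real unitary matrix $u$. The entry $u_{ij}$ has weight $\lambda_i\lambda_j$, and $\varphi(u_{ij}^*u_{kl})=\delta_{i,k}\delta_{j,l}(\lambda_id)^{-1}$.

By \cite[Th\'eor\`eme 1]{Ba97}, if $\zeta$ is a Haar unitary free from $M$, then the elements $\zeta u_{ij}$ generate $L^\infty(A_u(F))$ with its Haar state.

The \textit{cap} is the functional $e_k\otimes e_i\mapsto\delta_{k,\bar i}f_i$. Applied to the $j$-th column of a real matrix $\xi$ and any column $\eta$, it gives a multiple of $\sum_i\xi_{i\bar j}^*\eta_i$. By \cite{Ba96}, the fixed vectors of $u^{\otimes m}$ are spanned by the non-crossing pairings formed from the adjoint of the cap. Every such pairing of at least four points has an adjacent pair avoiding the first point. This gives:
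\begin{itemize}
\item[$(*)$] A fixed vector of $u^{\otimes m}$, $m\geq1$, is zero if it is annihilated by the caps at all pairs of adjacent legs. For $m\geq3$, the pairs not containing the first leg suffice.
\end{itemize}

The following is the length one case of the Haagerup inequality (compare \cite{Ve07}).

\begin{Lem}\label{haag}
We have $\|u_{ij}\|\leq(2/d)^{1/2}(\lambda_i^{-1/2}+\lambda_j^{1/2})$.
\end{Lem}
\begin{proof}
The irreducible corepresentations act on subspaces $H_m\subset(\mathbb{C}^I)^{\otimes m}$, with projections $p_m$. Their quantum dimensions satisfy $d_{m+1}=dd_m-d_{m-1}\geq dd_m/2$. By the orthogonality relations, $L^2(M)=\bigoplus_m\bar H_m\otimes H_m$. The operator $u_{ij}$ is the sum of a part raising $m$ by one and a part lowering $m$ by one. The raising part is $(d_m/d_{m+1})^{1/2}\lambda_i^{-1/2}$ times the tensor product of the contractions given by $p_{m+1}(e_i\otimes\cdot)$ and $p_{m+1}(e_j\otimes\cdot)$. The lowering part is the adjoint of the raising part of $u_{ij}^*=f_if_j^{-1}u_{\bar i\bar j}$.
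\end{proof}

From now on we assume \eqref{hyp}. Write $I=\{+\}\sqcup J\sqcup\{-\}$, where $\lambda_+=\lambda:=\|F\|^2$ and $\lambda_-=\lambda^{-1}$. Then $1\leq|J|\leq K$, and $K^{-1}\leq\lambda_j\leq K$ for $j\in J$. Put $\Lambda=\Lambda_F$. This group is generated by the numbers $\lambda_j/\lambda$, $j\in J$. Put also
\[
\varepsilon=\lambda^{-1/2},\qquad\sigma_-=1,\qquad\sigma_i=\varepsilon\quad(i\neq-).
\]
The letter $C$ in an estimate denotes a constant depending only on $K$. We assume that $\varepsilon$ is small in terms of $K$, which is the meaning of $\lambda(K)$. By Lemma~\ref{haag},
\begin{equation}\label{size}
\|u_{ij}\|\leq C\sigma_i\qquad(i\in I,\ j\in J\cup\{-\}).
\end{equation}
We write $x=(u_{ij})_{i\in I,j\in J}$ for the middle columns of $u$, and $z=(u_{i-})_{i\in I}$ for the last column. Put $p=zz^*$.

\subsection{\bf Free Brownian motion}

Let $g(t)$, $t\geq0$, be a family of real $I\times J$ matrices whose entries are Gaussian and free from $M$. We require that $g_{ij}(t)$ has weight $\lambda_i\lambda_j$, and that
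\[
\varphi(g_{ij}(s)^*g_{kl}(t))=\min(s,t)\,\delta_{i,k}\delta_{j,l}(\lambda_id)^{-1}.
\]
Then $W^*(g)\cong T_\Lambda$. Put $\cM=M*W^*(g)$.

\bigskip

{\bf $\bullet$ Symmetries}

\bigskip

By \eqref{wick}, a joint moment of $u$ and $g$ is a sum of nested products of covariances and Haar moments. Nested products of fixed vectors are fixed. Hence the following actions on $\cM$ leave $\varphi$ invariant (compare \cite{BK16}).
\begin{itemize}
\item The \textit{left action} $\beta\colon\cM\to M\otimes\cM$ of $A_o(F)$ is given by $\beta(u)=vu$ and $\beta(g)=vg$, where $v$ is the copy of $u$ in the first tensor factor. A matrix $y$ is \textit{covariant} if $\beta(y)=vy$. In that case $y^\sharp$ is covariant too.
\item The \textit{right action} of $A_o(F|_J)$ multiplies $x$ and $g$ on the right by the fundamental corepresentation. It fixes the other two columns of $u$.
\item The \textit{degree} is the $\mathbb{Z}$-grading in which $u_{i\pm}$ has degree $\pm1$, while $x$ and $g$ have degree $0$.
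\item The \textit{parity} is the $\mathbb{Z}/2\mathbb{Z}$-grading in which $u$ and $g$ are odd.
\end{itemize}

\bigskip

{\bf $\bullet$ Stochastic integrals}

\bigskip

Let $A$ be generated by eigenoperators. A \textit{symbol} of weight $w$ over $A$ is an element of weight $w$ of the form $\xi=\sum_\nu a_\nu g_{i_\nu j_\nu}b_\nu$. Here $a_\nu,b_\nu\in A$ are eigenoperators, $g$ stands for a copy of $g(1)$ free from $A$, and we require that
\[
|\xi|:=\inf\sum_\nu w(a_\nu)^{-1/2}\|a_\nu\|\,\|b_\nu\|\,(\lambda_{i_\nu}d)^{-1/2}<\infty,
\]
the infimum being over all such expressions. We have $\varphi(\xi^*\xi)\leq|\xi|^2$. Since $g$ is real,
\begin{equation}\label{symb}
|a\xi b|\leq w(a)^{-1/2}\|a\|\,|\xi|\,\|b\|,\qquad|\xi^*|=w^{1/2}|\xi|.
\end{equation}
We write $\xi\#\Delta$ for the result of substituting an increment $\Delta$ for $g$.

Suppose $A$ is free from the Brownian motion. A family $(\xi_s)$ is \textit{adapted} if $\xi_s$ is a symbol over $A\vee W^*(g(r)\mid r\leq s)$. The integral $\int\xi_s\#dg$ is defined in the usual way for step functions. The next lemma extends it to continuous adapted families. Part (1) is a non-tracial form of the Burkholder--Gundy inequality of \cite{BS98}.

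\begin{Lem}\label{BG}
There is an absolute constant $C_0$ such that the following hold for a continuous adapted family $(\xi_s)$ of weight $w$.
\begin{itemize}
\item[$\rm(1)$] $\|\int\xi_s\#dg\|\leq C_0(1+w^{1/2})(\int|\xi_s|^2ds)^{1/2}$.
\item[$\rm(2)$] Let $w\leq\theta\leq1$. Suppose $\xi_s$ is a finite sum $\sum_ka_{k,s}\eta_{k,s}$, where $\eta_{k,s}$ are symbols and $a_{k,s}$ are eigenoperators of weight at most $\theta$, all continuous and adapted. Put $c_s=\sum_kw(a_{k,s})^{-1/2}\|a_{k,s}\|\,|\eta_{k,s}|$. Then $\|\int\xi_s\#dg\|\leq C_0\theta^{1/4}(\int c_s^2ds)^{1/2}$.
\end{itemize}
\end{Lem}
\begin{proof}
Part (1) follows from (2) with $\theta=1$, applied to $\xi$ or to $\xi^*$. For (2), it suffices to treat step functions whose values are finite sums of monomials. Put $X_t=\int^t\xi_s\#dg$ and
\[
S_t=\begin{pmatrix}0&X_t\\X_t^*&0\end{pmatrix},\qquad Z_t=\begin{pmatrix}0&\xi_t\\\xi_t^*&0\end{pmatrix},\qquad\psi(m)=\varphi(m_{11})+w\varphi(m_{22}).
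\]
Then $S_t$ and $Z_t$ lie in the centralizer of $\psi$. Let $\Phi_t(m)=E(Z_tmZ_t)$, where $E$ is the expectation onto the coefficient algebra.

Let $m=\mathrm{diag}(m_1,m_2)\geq0$ have entries of weight $1$. For a monomial $ag_{ij}b$, with $q$ the left support of $a$, we have
\[
\|E((ag_{ij}b)^*m_1ag_{ij}b)\|=\frac{\|b\|^2\varphi(m_1aa^*)}{w(a)\lambda_id}\leq\frac{\|a\|^2\|b\|^2}{w(a)\lambda_id}\,\varphi(q)^{1/2}\varphi(m_1^2)^{1/2}.
\]
For the monomials of $\xi_t$ we have $\varphi(q)\leq\theta$. By the triangle inequality, $\|E(\xi_t^*m_1\xi_t)\|\leq\theta^{1/2}c_t^2\varphi(m_1^2)^{1/2}$. The same computation for $\xi_t^*$, using only $\varphi(q)\leq 1$, gives $\|E(\xi_tm_2\xi_t^*)\|\leq wc_t^2\varphi(m_2^2)^{1/2}$. Thus $\|\Phi_t(m)\|\leq\theta^{1/2}c_t^2\psi(m^2)^{1/2}$.

Put $\mu_k(t)=\psi(|S_t|^k)$. Since $|S_t|$ is diagonal and $\Phi_t$ is positive, $\|\Phi_t(S_t^l)\|\leq\theta^{1/2}c_t^2\mu_{2l}^{1/2}$. For even $m$, expanding an increment to second order gives
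\[
\mu_m'=\frac m2\sum_{k+l=m-2}\psi(S^k\Phi(S^l))\leq m\,\theta^{1/2}c_t^2\sum_{k+l=m-2,\ l\leq k}\mu_k\,\mu_{2l}^{1/2}.
\]
Here we used that the summand in the middle is symmetric in $k$ and $l$.

Put $\rho=(\theta^{1/2}\int^tc_s^2ds)^{1/2}$. We claim that $\mu_m\leq2(C_0\rho)^m(m+1)^{-4}$ for even $m$. This is clear for $m=0$. Assume it below $m$. By Cauchy--Schwarz, $\mu_k\leq4(C_0\rho)^k(k+1)^{-4}$ for all $k\leq m-2$. Since $k+1\geq m/2$ in the last sum, and $\sum_l(2l+1)^{-2}<\infty$, we obtain
\[
\mu_m'\leq C_1(\rho^2)'(C_0\rho)^{m-2}m^{-3}
\]
with $C_1$ absolute. Integration proves the claim if $C_0$ is large. Letting $m\to\infty$ gives $\|X_t\|\leq C_0\rho$.
\end{proof}

For $dX=\xi\#dg$ and $dY=\eta\#dg$ we have It\^o's rule
\[
d(XY)=(\xi Y+X\eta)\#dg+E(\xi\eta)\,dt.
\]
As in \cite{BS98}, for step functions this is the free law of large numbers for products of two increments. The general case follows by Lemma~\ref{BG}.

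\section{\bf A diffusion for the middle columns}

\subsection{\bf The equation}

A \textit{configuration} is a pair $(y,q)$, where $y$ is a real $I\times J$ matrix with $y_{ij}$ of weight $\lambda_i\lambda_j$, and $q$ is a self-adjoint $I\times I$ matrix with $q_{ik}$ of weight $\lambda_i/\lambda_k$. Put
\[
\|y\|_\sigma=\max_{i,j}\|y_{ij}\|/\sigma_i,\qquad\|q\|_\sigma=\max_{i,k}\|q_{ik}\|/(\sigma_i\sigma_k).
\]
By \eqref{size}, $(x,p)$ is a configuration with both norms at most some $R_0=R_0(K)$. We only consider configurations with $\|q\|_\sigma\leq R_0$ and $\|y\|_\sigma\leq R$. The number $R=R(K)\geq2R_0$ is fixed in Proposition~\ref{contr}, and the constants $C$ may depend on it.

Consider $I\times J$ matrices $\eta$ of symbols, with $\eta_{ij}$ of weight $\lambda_i\lambda_j$, and give them the norm $|\eta|=\max(\lambda_id)^{1/2}|\eta_{ij}|$. Then $|g|\leq1$. By \eqref{symb}, $\sharp$ is an isometry which exchanges the rows $i$ and $\bar i$. Define real-linear operators
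\[
\Pi\eta=y\Re(y^*\eta)+q\eta,\qquad\Pi'\eta=(\Pi\eta^\sharp)^\sharp.
\]
By \eqref{symb}, the weights cancel in each of the terms of $(\Pi\eta)_{il}$:
\begin{align*}
(\lambda_id)^{1/2}|q_{ik}\eta_{kl}|&\leq\|q_{ik}\|\,|\eta|,\\
(\lambda_id)^{1/2}|y_{ij}y_{kj}^*\eta_{kl}|&\leq\|y_{ij}\|\,\|y_{kj}\|\,|\eta|,\\
(\lambda_id)^{1/2}|y_{ij}\eta_{kj}^*y_{kl}|&\leq\|y_{ij}\|\,\|y_{kl}\|\,|\eta|.
\end{align*}
So the block of $\Pi$ from row $k$ to row $i$ has norm at most $C\sigma_i\sigma_k$, and that of $\Pi'$ has norm at most $C\sigma_{\bar i}\sigma_{\bar k}$. Since $\sigma_k\sigma_{\bar k}\leq\varepsilon$ for every $k$,
\begin{equation}\label{alt}
\text{an alternating product of $m$ factors $\Pi,\Pi'$ has norm at most $C^m\varepsilon^{m-1}$.}
\end{equation}
The same bounds hold for the Lipschitz constants in $(y,q)$. We may therefore define
\[
\xi(y,q)=(1-\Pi-\Pi'+\Pi\Pi'+\Pi'\Pi-\Pi\Pi'\Pi-\Pi'\Pi\Pi'+\cdots)g.
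\]
This matrix of symbols is real, and
\begin{equation}\label{tang}
\xi(y,q)=(1-\Pi)\eta,\qquad\text{where }\eta=(1-\Pi'+\Pi'\Pi-\cdots)g.
\end{equation}
Denoting rows by a single subscript, we have
\begin{equation}\label{rows}
\xi_j=g_j+r_j\quad(j\in J),\qquad\xi_-=g_--q_{--}g_--y_-\Re(y_-^*g_-)+r_-.
\end{equation}
The remainder $r$ has norm and Lipschitz constant at most $C\varepsilon$.

\begin{Pro}\label{contr}
Let $\kappa\in[1/4,1]$ and $a\in[-\infty,\infty)$. Let $(y_t,q)$, $t\geq a$, be a norm continuous adapted family of configurations, where $q$ is free from the increments of $g$ after time $a$. Put
\[
\Psi_q(y)_t=\int_a^te^{-\kappa(t-s)}\xi(y_s,q)\#dg.
\]
For a suitable $R=R(K)$ we have $\|\Psi_q(y)_t\|_\sigma\leq R/2$. For two such families in a common filtration,
\[
\|\Psi_q(y)_t-\Psi_{q'}(y')_t\|_\sigma\leq C\varepsilon^{1/2}\sup_s\|y_s-y_s'\|_\sigma+C\|q_{--}-q'_{--}\|+C\varepsilon\|q-q'\|_\sigma.
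\]
\end{Pro}
\begin{proof}
By reality, the row $+$ is determined by the row $-$ and is smaller by a factor $C\varepsilon$. So it suffices to treat the rows $i\in J\cup\{-\}$. For these, $\lambda_i\lambda_j\leq K^2$ and $(\lambda_id)^{-1/2}\leq C\sigma_i$.

Use \eqref{rows}. By Lemma~\ref{BG}(1), the terms $g$ and $q_{--}g_-$ contribute a constant independent of $R$, and $r$ contributes at most $C\varepsilon$. The entries of $y_-$ have weight at most $K\varepsilon^2$. So by Lemma~\ref{BG}(2), the term $y_-\Re(y_-^*g_-)$ contributes at most $C\varepsilon^{1/2}$. We can now choose first $R$ and then $\varepsilon$.

The second estimate is obtained in the same way. Here we apply Lemma~\ref{BG}(2) to $(y_--y_-')\Re(y_-^*g_-)+y_-'\Re((y_--y_-')^*g_-)$.
\end{proof}

Put $\Theta(y,q)=E(\xi(y,q)^*\xi(y,q))$, a $J\times J$ matrix over the coefficient algebra.

\begin{Lem}\label{kappa}
There are scalars $\kappa\in[1/4,1]$ and $\vartheta$ such that $\Theta(x,p)=2\kappa1$ and $\varphi(\xi(x,p)^*g)=\vartheta1$.
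\end{Lem}
\begin{proof}
The operators $\Pi$ and $\sharp$ preserve covariance, so $\xi=\xi(x,p)$ is covariant and $\xi^*\xi$ is $\beta$-invariant. Since $\beta$ is ergodic on $M$, we get $\varphi(a\xi^*\xi)=\varphi(a)\varphi(\xi^*\xi)$ for $a\in M$. Thus $\Theta(x,p)=\varphi(\xi^*\xi)$.

Similarly, $\xi$ transforms like $g$ under the right action. So the matrices $\varphi(\xi^*\xi)$ and $\varphi(\xi^*g)$ commute with the fundamental corepresentation of $A_o(F|_J)$, which is irreducible. Hence they are scalar.

To estimate $\kappa$, note that the entries of the rows $i\neq-$ of $\xi$ have $L^2$-norm at most $C\varepsilon$. In the row $-$ we have $\varphi(g_{-j}^*g_{-j})=\lambda/d$. The other terms in \eqref{rows} are at most $C\varepsilon^{1/2}$, by Lemma~\ref{BG} and since $p_{--}=u_{--}u_{--}^*$ with $w(u_{--})=\varepsilon^4$. So $|2\kappa-1|\leq C\varepsilon^{1/2}$.
\end{proof}

We fix this $\kappa$. By Proposition~\ref{contr} and Picard iteration, the equation
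\begin{equation}\label{sde}
dx_t=\xi(x_t,p)\#dg-\kappa x_t\,dt,\qquad x_0=x,
\end{equation}
has a unique adapted solution on $[0,\infty)$ with $\|x_t\|_\sigma\leq R$. The same holds for any initial configuration of norm at most $R/2$, and the solution is a Lipschitz function of the initial value. The Picard iterates starting from $x$ are covariant, odd and of degree $0$. Hence so is $x_t$.

\subsection{\bf Stationarity}

Consider words in the entries of $u$. The \textit{height} of a position in a word is the sum of the degrees of the letters to its left. A word is \textit{low} if it has degree $0$ and all its heights are non-positive. It is a \textit{past word} if, in addition, it has no letter of degree $0$ at height $0$.

Let $N\subset N^+$ be the von Neumann algebras spanned by the past words and by the low words, respectively. Then $N^+=N\vee W^*(x)$, and $p$ has entries in $N$.

\begin{Lem}\label{rigid}
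Consider a von Neumann algebra with an action of $A_o(F)$ leaving $\varphi$ invariant and containing a covariant copy of $u$. Let $y$ be a real covariant $I\times J$ matrix with $y^*y=1$ and $py=0$.
\begin{itemize}
\item[$\rm(1)$] The pairs $(N,y)$ and $(N,x)$ have the same joint distribution.
\item[$\rm(2)$] If the entries of $u$ and $y$ are eigenoperators, then every covariant $I\times J$ matrix $Z$ satisfies $E_{N\vee W^*(y)}(Z)=y\,\varphi(y^*Z)$.
\end{itemize}
\end{Lem}
\begin{proof}
The algebra $N\vee W^*(y)$ is spanned by low words in which the letters of degree $0$ at height $0$ are taken from $y$. Fix the column indices of such a word, of length $m$, and let the row indices vary. We obtain a tensor $W$, covariant for $u^{\otimes m}$.

A letter from $y$ can be adjacent only to another such letter, to a letter $u_{i+}$ on its left, or to a letter $u_{i-}$ on its right. The relations $u^*u=1$, $y^*y=1$ and $z^*y=0$ therefore show that a cap at two adjacent legs turns $W$ into a scalar multiple of a shorter tensor of the same kind. The scalar is the same for $y$ as for $x$.

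Now $\varphi(W)$ is a fixed vector. By induction on $m$, the difference between its values for $y$ and for $x$ is annihilated by all caps. So (1) follows from $(*)$.

For (2), put $Z'=Z-y\varphi(y^*Z)$ and let $Z''$ be a column of $(Z')^\sharp$. We must show that the fixed vector $\varphi(Z''\otimes W)$ of $u^{\otimes(m+1)}$ is zero. For $m=0$ there is no non-zero fixed vector. For $m=1$, its cap is a multiple of an entry of $\varphi(Z'^*y)=0$. For $m\geq2$, use induction and the second part of $(*)$.
\end{proof}

Put $c(y)=\|y^*y-1\|+\|py\|$.

\begin{Lem}\label{theta}
There are $c_0,L>0$, depending on $F$, with the following property. If $(y,p)$ is a configuration over $\cM$ with $y$ covariant and $c(y)\leq c_0$, then $\|\Theta(y,p)-2\kappa\|\leq L\,c(y)$.
\end{Lem}
\begin{proof}
\textit{Step 1.} Call $y_{ij}/\sigma_i$, their adjoints, and $q_{ik}/(\sigma_i\sigma_k)$ the normalized entries. The estimate \eqref{alt} was obtained monomial by monomial. So the products of length $m$ contribute to $\xi(y,q)_{ij}$ at most $C^m$ terms $\alpha\,ag_{kl}b$. Here $a,b$ are words of total length at most $2m$ in the normalized entries, and $\alpha$ is a scalar, independent of the configuration, with
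\[
|\alpha|\,w(a)^{-1/2}(\lambda_kd)^{-1/2}\leq C^m\varepsilon^{m-1}(\lambda_id)^{-1/2}.
\]
The expectation $E((ag_{kl}b)^*a'g_{k'l'}b')$ vanishes unless $(k,l)=(k',l')$ and $w(a)=w(a')$. In that case it equals $(w(a)\lambda_kd)^{-1}\varphi(a'a^*)\,b^*b'$. Hence each entry of $\Theta$ is a series
\[
\sum_\nu\alpha_\nu\,\varphi(A_\nu)B_\nu,\qquad\text{with}\quad\sum_\nu|\alpha_\nu|(2R)^{\ell_\nu}<\infty,
\]
where $A_\nu,B_\nu$ are words in the normalized entries, of total length $\ell_\nu$. This series makes sense in any von Neumann algebra with a state, whether or not the entries are eigenoperators. It is a Lipschitz function of normalized entries of norm at most $R$. We denote it again by $\Theta$.

\textit{Step 2.} We find a real $y'$ with $y'^*y'=1$, $py'=0$ and $\|y-y'\|\leq Cc(y)$. Assume $c_0\leq\varepsilon$. Then $y_-^*y_-$, $u_{--}^*u_{--}$ and $u_{--}^*y_-$ are within $C\varepsilon$ of $1$, $1$ and $0$, respectively.

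For $a=a^*\in M_J(\cM)$ and $b\in M_{1,J}(\cM)$, let $\eta$ be the matrix whose only non-zero row is $\eta_-=y_-a+u_{--}b$. Put $y'=y+\eta+\eta^\sharp$, and note that $\|\eta^\sharp\|\leq C\varepsilon\|\eta\|$. The quadratic map $(a,b)\mapsto(y'^*y'-1,\,z^*y')$ has bounded second derivative. Its derivative at $0$ is within $C\varepsilon$ of $(a,b)\mapsto(2a,b)$. By the contraction principle, it has a zero of norm at most $Cc(y)$ if $c_0$ is small.

\textit{Step 3.} Work in $M\otimes\cM$, with $A_o(F)$ acting on the first factor. The pair $(vy,vpv^*)=\beta(y,p)$ has the distribution of $(y,p)$. By Lemma~\ref{rigid}(1), applied to $vu$ and $vy'$, the pair $(vy',vpv^*)$ has the distribution of $(x,p)$. The state is faithful, so the normalized entries of both pairs have norm at most $R$, and $\Theta(vy',vpv^*)=2\kappa$. Therefore
\[
\|\Theta(y,p)-2\kappa\|=\|\Theta(vy,vpv^*)-\Theta(vy',vpv^*)\|\leq L\,c(y).\qedhere
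\]
\end{proof}

\begin{Pro}\label{stat}
For all $t\geq0$ we have $x_t^*x_t=1$ and $px_t=0$. In particular, $(N,x_t)$ has the same distribution as $(N,x)$.
\end{Pro}
\begin{proof}
Put $a_t=x_t^*x_t-1$, $b_t=px_t$ and $\xi_t=\xi(x_t,p)$. By It\^o's rule,
\begin{align*}
da_t&=2\Re(x_t^*\xi_t)\#dg+(\Theta(x_t,p)-2\kappa-2\kappa a_t)\,dt,\\
db_t&=(p\xi_t)\#dg-\kappa b_t\,dt.
\end{align*}
Write $\xi_t=(1-\Pi)\eta_t$ as in \eqref{tang}. Since $p$ is a projection,
\[
\Re(x_t^*\xi_t)=-\Re\big(a_t\Re(x_t^*\eta_t)+b_t^*\eta_t\big),\qquad p\xi_t=-b_t\Re(x_t^*\eta_t).
\]
By Lemmas~\ref{BG} and~\ref{theta}, as long as $c(x_s)\leq c_0$ on $[0,t]$ we get
\[
c(x_t)\leq L'\Big(\int_0^tc(x_s)^2ds\Big)^{1/2}+L'\int_0^tc(x_s)\,ds,
\]
with $L'$ depending on $F$. Gronwall's lemma and continuity give $c(x_t)=0$ for all $t$. The last assertion is Lemma~\ref{rigid}(1).
\end{proof}

\subsection{\bf Time reversal}

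Let $\cF_t=N^+\vee W^*(g(r)\mid r\leq t)$. Let $\cG_t$ be generated by $N$, $x_t$ and the increments of $g$ after time $t$. Then $x_r$ has entries in $\cG_t$ for $r\geq t$, so the algebras $\cG_t$ decrease. Define
\[
\hat g(t)=\vartheta\int_0^tx_r\,dr-g(t).
\]
The increments of $\hat g$ after time $t$ have entries in $\cG_t$.

\begin{Pro}\label{rev}
For every $T$, the increments of $\hat g$ on $[0,T]$ have the same distribution as those of $g$, and they are free from $\cG_T$. Moreover
\begin{equation}\label{back}
x_s=\int_s^\infty e^{-\kappa(r-s)}\xi(x_r,p)\#d\hat g,
\end{equation}
where the integral is taken in reversed time, with respect to the filtration $(\cG_r)$.
\end{Pro}
\begin{proof}
In this proof the constants in $O(\cdot)$ may depend on $F$, and all estimates are in operator norm unless stated otherwise.

\textit{Backward martingales.} The increments of $g$ after $t$ are free from $\cF_t$. So $E_{\cG_t}$ agrees with $E_{N\vee W^*(x_t)}$ on $\cF_t$. For $s\leq t$, equation \eqref{sde}, Lemma~\ref{kappa} and Proposition~\ref{stat} give
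\[
\varphi(x_t^*x_s)=e^{-\kappa(t-s)},\qquad\varphi\big(x_t^*(g(t)-g(s))\big)=\vartheta\int_s^te^{-\kappa(t-r)}dr.
\]
By Lemma~\ref{rigid}(2), $E_{\cG_t}$ sends $x_s$ and $g(t)-g(s)$ to these scalars times $x_t$. In particular $\vartheta$ is a real number and $\hat g$ is a real matrix. We also obtain
\begin{equation}\label{mart}
E_{\cG_t}(\hat g(t)-\hat g(s))=0,\qquad E_{\cG_t}\Big(x_s-x_t+\kappa\int_s^tx_r\,dr\Big)=0.
\end{equation}

\textit{The distribution of $\hat g$.} The argument is that of the free L\'evy characterization (compare \cite{Da14}). Let $g'$ be a copy of $g$ free from $\cM$. Fix a polynomial in finitely many increments on $[0,T]$, with coefficients in the $*$-algebra generated by $N$, $x_T$ and the increments of $g$ after $T$. Let $f(s)$ be its expectation when we use the increments of $g'$ on $[0,s]$ and those of $\hat g$ on $[s,T]$. We must show that $f(0)=f(T)$.

Take an interval $[s,s+\tau]$ whose interior contains none of the times occurring in the polynomial. Expand $f(s)$ and $f(s+\tau)$ in the increment over this interval, which is $O(\tau^{1/2})$. The two expansions have the same coefficients, and these lie in $\cG_{s+\tau}\vee W^*(g'(r)\mid r\leq s)$. The terms of order zero agree. Those of order one vanish, by \eqref{mart} and freeness of $g'$. Those of order at least three are $O(\tau^{3/2})$.

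For the terms of order two, note that the increment of $\hat g$ is $-\Delta+O(\tau)$, where $\Delta=g(s+\tau)-g(s)$. In the coefficients, replace $x_r$ for $r\geq s+\tau$ by the solution of \eqref{sde} which starts at time $s+\tau$ from the value $x_s$. This is allowed because $\|x_s\|_\sigma\leq R_0$, by Proposition~\ref{stat}. It changes the coefficients by $O(\tau^{1/2})$ and makes them free from $\Delta$. So the terms of order two are given by the same Wick rule in both expansions, up to $O(\tau^{3/2})$.

Thus $f(s+\tau)-f(s)=O(\tau^{3/2})$, uniformly in $s$. Summing over finer and finer partitions gives $f(0)=f(T)$.

\textit{The backward equation.} Let $\xi^{(m)}$ be the polynomial obtained by truncating the series for $\xi$ at length $m$. For an interval $[r,r+\tau]$, put
\[
D_r=x_r-x_{r+\tau}+\kappa\int_r^{r+\tau}x_t\,dt-\xi^{(m)}(x_{r+\tau},p)\#\big(\hat g(r+\tau)-\hat g(r)\big).
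\]
Its entries lie in $\cG_r$, and $E_{\cG_{r+\tau}}(D_r)=0$ by \eqref{mart}. By \eqref{sde} and Lemma~\ref{BG},
\[
D_r=-(\xi-\xi^{(m)})(x_r,p)\#\big(g(r+\tau)-g(r)\big)+O_m(\tau).
\]
Hence $\|D_r\|\leq\delta_m\tau^{1/2}+O_m(\tau)$, where $\delta_m\to0$. Along a partition of $[s,T]$, the $D_r$ are entrywise orthogonal in $L^2$. So the entries of their sum have $L^2$-norm at most $\delta_mT^{1/2}+O_m(\tau^{1/2})$. Letting $\tau\to0$ and then $m\to\infty$, we get
\[
x_s=x_T-\kappa\int_s^Tx_r\,dr+\int_s^T\xi(x_r,p)\#d\hat g.
\]
Variation of constants and $T\to\infty$ give \eqref{back}.
\end{proof}

\begin{Cor}\label{fun}
Each $x_s$ has entries in $W^*(p,\hat g)$. Let $A\supset N$ be generated by eigenoperators and free from $\hat g$. Let $q\in M_I(A)$ be self-adjoint, with $q_{ik}$ of weight $\lambda_i/\lambda_k$ and $\|q\|_\sigma\leq R_0$. Then there is a matrix $y$ over $W^*(q,\hat g)$ with
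\[
\|x-y\|_\sigma\leq C\|p_{--}-q_{--}\|+C\varepsilon\|p-q\|_\sigma.
\]
\end{Cor}
\begin{proof}
Apply Proposition~\ref{contr} to $\hat g$ in reversed time, with $a=-\infty$. By \eqref{back}, the process $(x_s)$ is the unique fixed point of the contraction $\Psi_p$. So it is the limit of the iterates $\Psi_p^m(0)$, and $x_s$ is a function of $p$ and of the increments of $\hat g$ after $s$. In particular, it is adapted to the filtration generated by $A$ and these increments. Let $y$ be the value at time $0$ of the fixed point of $\Psi_q$ in this filtration, and use the Lipschitz estimate.
\end{proof}

\section{\bf Proofs of main theorems}

\subsection{\bf A free product decomposition}

We now allow the entries of $g$ as further letters of degree $0$, called \textit{noise letters}. Let $\cN\subset\cN^+$ be the von Neumann algebras spanned by the past words and by the low words in this larger alphabet. Put $\cE=\sum_i\cN^+u_{i+}$. Then
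\begin{equation}\label{edge}
\cE^*\cE\subset\cN,\qquad\cE\cE^*\subset\cN^+,\qquad\cN^+\cE\cN\subset\cE.
\end{equation}
Indeed, the first inclusion is clear, and $\cN$ is generated by $\cE^*\cE$. The second follows from $u_{i+}u_{k+}^*=(1-xx^*-p)_{ik}$. The first two give $\cE\cN\cE^*\subset\cN^+$, and the third then follows from $\sum_ku_{k+}^*u_{k+}=1$.

\begin{Lem}\label{past}
The family $\hat g$ is free from $\cN$.
\end{Lem}
\begin{proof}
Put $\cC=N^+\vee W^*(g)$. This algebra contains $\hat g$, which is free from $N$ by Proposition~\ref{rev}. So it suffices to show that $\cN$ and $\cC$ are free with amalgamation over $N$.

By repeatedly inserting $1=\sum_iu_{i-}^*u_{i-}$, we can return to height $0$ between any two noise letters of a past word. Hence $\cN$ is generated by $N$ and the past words $X=asb$, where $s$ is a noise letter at a negative height and $a,b$ are words in $u$.

In the Wick expansion of a word, two noise letters can be paired only if they have the same height, since $\varphi$ vanishes in non-zero degrees. The algebra $\cC$ is spanned by low words with all noise letters at height $0$. So in a product of such words and elements $X$, the letters $s$ are paired only with each other. This says that the elements $X$ form a $\cC$-valued semicircular system, with covariance
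\[
E_{\cC}(XcX')=\varphi(ss')\,\varphi(bca')\,ab'=w(b)\,\varphi(ss')\,\varphi(ca'b)\,ab'\qquad(c\in\cC).
\]
This vanishes unless $s$ and $s'$ have the same height, and in that case $a'b$ and $ab'$ lie in $N$. The covariance therefore takes values in $N$ and depends only on $E_N(c)$. By the cumulant criterion for freeness with amalgamation \cite{NSS02}, the system is free from $\cC$ over $N$.
\end{proof}

We next construct the type I part. Put
\[
\alpha=u_{--}=u_{++}^*,\qquad\gamma=u_{-+},\qquad h_j=u_{-j},\qquad k_j=u_{\bar j+}^*\qquad(j\in J),
\]
and regard $h$ and $k$ as rows. The weights are $w(\alpha)=\lambda^{-2}$, $w(\gamma)=1$ and $w(h_j)=w(k_j)=\lambda_j/\lambda$. Call $\alpha$, $\gamma$, $h_j$, $k_j$ and $\varepsilon^{-1}u_{jl}$ $(j,l\in J)$ the \textit{basic entries}. They have norm at most $C$. Every other entry of $u$, apart from $\alpha^*$ and the $k_j^*$, is a scalar of size at most $C\varepsilon$ times a basic entry or its adjoint.

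With constants depending only on $K$, unitarity of $u$ therefore gives
\begin{equation}\label{rel}
\begin{gathered}
\gamma\gamma^*+hh^*+\alpha\alpha^*=1=\gamma^*\gamma+kk^*+\alpha\alpha^*,\\
\alpha^*\alpha,\ h^*h,\ k^*k=1+O(\varepsilon^2),\qquad\alpha^*h,\ \alpha^*k=O(\varepsilon^2),\\
\gamma\alpha,\ \gamma k,\ \gamma^*\alpha,\ \gamma^*h=O(\varepsilon).
\end{gathered}
\end{equation}
Let $o$ be the polar part of $\hat g_{j\bar j}(1)$, for some $j\in J$. This element is semicircular or circular, so $o$ is an odd unitary of weight $1$ in $W^*(\hat g)\subset\cN^+$. Define
\[
V=\alpha(\alpha^*\alpha)^{-1/2},\qquad e=1-VV^*,\qquad\gamma'=\gamma+\sum_{j\in J}h_j\,o\,k_j^*.
\]
By \eqref{rel}, both $\gamma'^*\gamma'$ and $\gamma'\gamma'^*$ equal $e+O(\varepsilon)$, while $\gamma'V$ and $V^*\gamma'$ are $O(\varepsilon)$. So
\[
U=e\gamma'e\,(1-e+e\gamma'^*e\gamma'e)^{-1/2}
\]
is a unitary of the corner $e\cM e$. We also have
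\begin{equation}\label{inv}
\alpha=V+O(\varepsilon^2),\qquad k_j^*=o^*h_j^*U+O(\varepsilon),\qquad\gamma=U-\sum_jh_j\,o\,k_j^*+O(\varepsilon).
\end{equation}

The element $V$ is an odd isometry of weight $\lambda^{-2}$, and $U$ is odd of weight $1$. By \eqref{edge}, $V^*$ and $U$ belong to $\cE$. In particular they have degree $1$, so $U$ is a Haar unitary of the corner. Put
\[
B=W^*(V,U),\qquad D=B\vee W^*(\hat g).
\]

\begin{Lem}\label{free}
The algebras $B$ and $W^*(\hat g)$ are free, and $E_D(\cN)\subset\cN$.
\end{Lem}
\begin{proof}
Consider words $W$ of degree $0$ in the letters $V,U,V^*,U^*$ and the entries of $\hat g$. We again call the latter noise letters. A \textit{peak} is a letter of degree $1$ followed immediately by one of degree $-1$. The relations
\[
V^*V=1,\qquad V^*U^*=UV=0,\qquad UU^*=1-VV^*
\]
remove all peaks, without changing the heights of the noise letters.

Suppose that $W$ has no peak, and let $H\geq0$ be its maximal height. If no noise letter has height $H$, then $H=0$, and $W\in\cN$ by \eqref{edge}. Otherwise, let $s_1,\ldots,s_m$ be the noise letters of height $H$, from left to right, and let $f\in\cN$. Since all letters are eigenoperators, we can rotate $fW$ cyclically so that it starts with $s_1$. It then has the form $s_1a_1\cdots s_ma_m$, where all $a_l\in\cN$ by \eqref{edge}, and $f$ occurs in $a_m$. Apply Lemma~\ref{past} and \eqref{wick}, and rotate back. We obtain
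\begin{equation}\label{rec}
\varphi(fW)=\sum_{l=2}^m\varphi(s_1s_l)\,\varphi(W_l')\,\varphi(fW_l''),
\end{equation}
where $W_l'$ is the part of $W$ strictly between $s_1$ and $s_l$, and $W_l''$ is $W$ with $s_1W_l's_l$ deleted. No rotation factor remains, because $s_1W_l's_l$ has weight $1$ in every non-zero term.

By induction on the number of noise letters, \eqref{rec} gives $E_{\cN}(W)\in D$. On words of non-zero degree, $E_{\cN}$ vanishes. Hence $E_{\cN}(D)\subset D$. The Jones projections of $\cN$ and $D$ therefore commute, which gives $E_D(\cN)\subset\cN$.

Now take $f=1$. A word containing a noise letter can be rotated so that it starts with one of the highest noise letters. After peaks are removed, \eqref{rec} applies. So \eqref{rec} determines $\varphi$ on $D$ from its restriction to $B$. The free product state on $B*W^*(\hat g)$ has the same weights and vanishes in non-zero degrees. By \eqref{wick}, it satisfies the same recursion. Thus the two states agree.
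\end{proof}

\begin{Thm}\label{dec}
We have $M*W^*(g)=B*W^*(\hat g)$.
\end{Thm}
\begin{proof}
By Lemma~\ref{free}, it remains to show that $D=\cM$. Let $\delta$ be the largest operator norm distance from a basic entry to $D$. Let $\delta_0$ be the same quantity for the entries $h_j$ and $\varepsilon^{-1}u_{jl}$ only.

Suppose $\delta>0$, and put $\|a\|'=\|a\|+\delta^{-1}\dist(a,D)$. This norm satisfies $\|ab\|'\leq2\|a\|'\|b\|'$, and it is at most $C$ on the basic entries and on $V,U,o$. The relations \eqref{rel} and \eqref{inv} came from polynomial identities in these elements, and from power series in quantities which are $O(\varepsilon)$. So they hold for the norm $\|\cdot\|'$ as well. Since $V,U,o\in D$, we get from \eqref{inv}
\[
\dist(\alpha,D)\leq C\varepsilon^2\delta,\qquad\delta\leq C\delta_0+C\varepsilon\delta.
\]

Put $q=E_D(p)$. Its entries lie in $\cN$ by Lemma~\ref{free}. They have the same weights as those of $p$, and $\|q\|_\sigma\leq R_0$. Each $z_i/\sigma_i$ is a bounded multiple of a basic entry or its adjoint, and $p_{--}=\alpha\alpha^*$. Therefore
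\[
\|p-q\|_\sigma\leq C\delta,\qquad\|p_{--}-q_{--}\|\leq C\varepsilon^2\delta.
\]
By Lemma~\ref{past}, we may apply Corollary~\ref{fun} with $A=\cN$. It gives a matrix $y$ over $D$ with $\|x-y\|_\sigma\leq C\varepsilon\delta$. Thus $\delta_0\leq C\varepsilon\delta$, and so $\delta\leq C\varepsilon\delta$. This is impossible for small $\varepsilon$.

Hence $\delta=0$ and $M\subset D$. By Corollary~\ref{fun}, all $x_r$ then have entries in $D$. So does $g(t)=\vartheta\int_0^tx_r\,dr-\hat g(t)$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{B}}

The elements $h_j(h_j^*h_j)^{-1/2}\in M$ are isometries whose weights $\lambda_j/\lambda<1$ generate $\Lambda$. By Lemma~\ref{corner}(1), Theorem~\ref{dec} and Lemma~\ref{corner}(2),
\[
M*\LZ\cong M*T_\Lambda\cong B*T_\Lambda\cong T_\Lambda.
\]
\qed

\subsection{\bf Proofs of Theorem \ref{A} and the corollary}

We first find an odd unitary of weight $1$ in $M$. By \eqref{rel}, the rows $(\alpha,h)$ and $(\alpha,k)$ have invertible Gram matrices. Let $r=(r_a)_a$ and $s=(s_a)_a$ be their polar parts. Each is a family of odd isometries with orthogonal ranges. Moreover $w(r_a)=w(s_a)$, and $\sum_aw(s_a)<1$.

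By the first line of \eqref{rel}, $\gamma_0=\gamma(1-ss^*)$ is a partial isometry from $1-ss^*$ onto $1-rr^*$. Put
\[
o_M=\sum_{m\geq0}\ \sum_{a_1,\ldots,a_m}r_{a_1}\cdots r_{a_m}\,\gamma_0\,s_{a_m}^*\cdots s_{a_1}^*.
\]
The summands have mutually orthogonal initial projections and mutually orthogonal final projections. Both families sum to $1$, because $(\sum_aw(s_a))^m\to0$. So $o_M$ is an odd unitary of weight $1$.

Let $\zeta$ be a Haar unitary free from $M$. The algebra generated by the elements $\zeta u_{ij}$ contains all $u_{ij}^*u_{kl}$, and hence $M_{\rm ev}$. It then contains $\zeta u_{ij}M_{\rm ev}$, and hence $\zeta o_M$. Conversely, $\zeta u_{ij}=(\zeta o_M)(o_M^*u_{ij})$. Since $\zeta o_M$ is a Haar unitary free from $M$, Banica's theorem gives $L^\infty(A_u(F))\cong M_{\rm ev}*\LZ$.

The even isometries $o_Mh_j(h_j^*h_j)^{-1/2}$ have weights generating $\Lambda$. So Lemmas~\ref{corner}(1) and~\ref{even} give
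\[
L^\infty(A_u(F))\cong M_{\rm ev}*T_\Lambda\cong\cM_{\rm ev}.
\]

We now compute $\cM_{\rm ev}$ from the other decomposition in Theorem~\ref{dec}. The family $\hat g$ is odd. The algebra $B$ contains the odd central unitary $o_B=\sum_mV^mUV^{*m}$, which has weight $1$. Its even part is generated by the isometry $Vo_B^*$, of weight $\lambda^{-2}\in\Lambda$, and the Haar unitary $U^2$ of the corner. By Lemmas~\ref{even} and~\ref{corner}(2),
\[
\cM_{\rm ev}\cong B_{\rm ev}*T_\Lambda\cong T_\Lambda.
\]
All these isomorphisms preserve the states. This proves Theorem~\ref{A}.

Part (1) of the corollary follows from the results of \cite{Sh97} recalled in Subsection~2.1. For part (2), take $K=n_0$ and note that $\Lambda_{F_n}=\lambda^{\mathbb{Z}}$. \qed

\section{\bf Further remarks}

\subsection{\bf The role of the hypothesis}

The symmetry arguments, namely Lemmas~\ref{rigid} and~\ref{past} and the identities \eqref{mart}, involve no small parameter. Condition \eqref{hyp} is used to sum the series defining $\xi$, to make the diffusion contractive, and to obtain \eqref{inv}. It says that the noise in the middle columns lies almost entirely in one row, where the constraints $x^*x=1$ and $px=0$ affect only a small part of it. Nothing of this kind is true when $F$ is unitary, and our argument says nothing about that case.

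\subsection{\bf Remaining questions}

The Brownian motion is auxiliary, and Theorem~\ref{dec} describes $M$ only after it has been adjoined. For $A_u(F)$, the free Haar unitary in Banica's description absorbs it. For $A_o(F)$ we have no such unitary, and we do not know whether $L^\infty(A_o(F))$ itself is isomorphic to $T_{\Lambda_F}$ under \eqref{hyp}. We also do not know whether Theorem~\ref{A} holds for every $F$ which is not a multiple of a unitary.

\end{document}
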